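\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\GG}{\mathfrak G}
\newcommand{\KK}{\mathfrak K}
\newcommand{\MM}{\mathfrak M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\vir}{^{\mathrm{vir}}}

\title[Integral virtual cycles]{Integral virtual cycles and Gromov--Witten classes in arbitrary characteristic}
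\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Gromov--Witten invariants are meant to count curves, so one would like them to be integers. For semi-positive symplectic manifolds, Ruan and Tian \cite{RT1,RT2} defined them by counting solutions of a generically perturbed equation, and their invariants with a fixed stable domain are integers by construction. The algebraic theory is due to Li and Tian \cite{LT} and to Behrend and Fantechi \cite{BF,Bh}. The main theorem of \cite{LT} produces a virtual cycle on the space of stable maps to a smooth projective variety in characteristic zero, and proves deformation invariance and the composition laws. Poma \cite{Po} extended the theory to schemes over a Dedekind domain. In all these algebraic constructions the coefficients are rational, because stable maps have automorphisms.

Integral theories are known over the complex numbers. Following Fukaya--Ono \cite{FO} and Parker \cite{Pk}, Bai and Xu constructed integral homology classes for every compact symplectic manifold \cite{BX1}, and later an associative product on integral Floer homology \cite{BX2}. There are related theories in bordism \cite{AB} and in Morava-local cohomology \cite{AMS}. Bai and Xu ask for an algebro-geometric interpretation of their classes. They also point out that the composition law should involve a deformed Poincar\'e duality, as it does in quantum $K$-theory \cite{Gi,Le}. The latter theory gives algebraic proofs of numerical integrality statements in characteristic zero \cite{Ch}.

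These methods do not give classes in integral Chow groups, and they do not apply in characteristic $p$. There a variety need not lift to characteristic zero, and the automorphism group of a stable map need not be reduced or linearly reductive. As far as we know, it has been open whether the three-point genus zero invariants of a Fano variety in characteristic $p$ are integers. In this paper we construct Gromov--Witten classes with integer coefficients in all genera and all characteristics, prove their composition laws, and identify them with the usual classes in the semi-positive range.

The idea is to compactify the space of maps $C\to X$ by a scheme. We use those subschemes $\Gamma\subset C\times X$ for which the abstract morphism $\Gamma\to C$ is a flat limit of isomorphisms. The curve $\Gamma$ may be non-reduced, and the stack $\GG$ of such limits may be very singular. However, $\GG$ has pure dimension and is flat over $\ZZ$, and maps from any curve to a smooth variety have a two-term obstruction theory. This is enough to define a virtual cycle, and it has no denominators.

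Let $r=\dim X$ and $c_1(\beta)=-K_X\cdot\beta$. We call a curve class $\beta$ \emph{critical} if it is represented by a genus zero stable map over the algebraic closure of the ground field and
$$3-r\le c_1(\beta)<0 .$$
We call $X$ \emph{semi-positive} if it has no critical class. This holds when $-K_X$ is nef, and when $r\le3$. Chow groups have integer coefficients unless we say otherwise. For quotient stacks they are those of \cite{EG}.

\begin{main}
Let $X$ be smooth and projective, of relative dimension $r\ge1$, over a field or a Dedekind domain. For every curve class $\alpha$ and all $g,n$ with $2g+n\ge3$ there is a canonical class
$$I_{g,n,\alpha}\in A^*(\Mbar_{g,n}\times X^n)$$
of relative dimension $(3-r)(g-1)+n+c_1(\alpha)$, with the following properties.
\begin{enumerate}
\item The classes are equivariant for permutations of the markings. They are defined for smooth projective families and commute with base change. Hence they are invariant under deformation, including reduction modulo $p$.
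\item Put $I_{g,n}=\sum q^\alpha I_{g,n,\alpha}$. There is a series $\eta\in A^*(X\times X)[u,v][[q]]$, with constant term the diagonal, such that the pull-backs of $I_{g,n}$ under the two clutching morphisms are
$$\langle I_{g_1,n_1+1}\times I_{g_2,n_2+1},\,\eta\rangle\qquad\text{and}\qquad\langle I_{g-1,n+2},\,\eta\rangle .$$
Here $u,v$ are the Chern classes of the tangent lines at the two glued points, and the bracket means multiplying and integrating over the two corresponding factors $X$.
\item Let the ground ring be a field of any characteristic. Suppose that $\alpha$ is not of the form $2\beta+\gamma$ with $\beta$ critical and $\gamma$ effective or zero. Then the image of $I_{g,n,\alpha}$ in the rational Chow group is the usual Gromov--Witten class. In particular this holds for all $g,n,\alpha$ if $X$ is semi-positive.
\item The hypothesis in {\rm(3)} cannot be omitted. There is a toric fourfold whose usual class for $(g,n)=(0,3)$ and some $\alpha=2\beta+\gamma$ has no integral lift.
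\end{enumerate}
\end{main}

Thus the usual classes are integral algebraic cycles for all Fano varieties, Calabi--Yau varieties and threefolds, over any field. By (4), one cannot simply replace $\mathbf Q$ by $\ZZ$ in the theorem of Li and Tian for all $X$. Parts (1) and (2) give an integral theory for all $X$, and their identities include torsion. In particular every smooth projective variety has an associative quantum Chow ring over $\ZZ$.

Some questions are left open. We obtain the divisor axiom, and the fundamental class axiom for $\Mbar_{g,n+1}\to\Mbar_{g,n}$, only through (3), hence modulo torsion and under its hypothesis. Outside that range we give no formula relating $I_{g,n}$ to the usual classes. We do not compare our classes with those of \cite{BX1}.

Several tools are borrowed. Virtual classes relative to a singular stack appear in \cite{BF,Mn}, and Lemma \ref{indep} is the argument of Fulton and Siebert \cite{Si}. The dimension count behind (3) is an algebraic form of the one in \cite{RT1}. The idea of gaining transversality by deforming only a neighborhood of the curves is due to Pardon \cite{Pa}, in the analytic category.

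Section 1 studies the stack $\GG$. Section 2 constructs the classes and proves (1). Section 3 proves (2), using the virtual cycle of a non-separated moduli scheme. Section 4 proves (3). Section 5 contains the numerical consequences and the example (4).

\section{Limits of the identity map}

This section introduces the stack which takes the place of the stack of prestable curves. A \emph{nodal curve} is a proper reduced curve with at most nodes and with distinct smooth marked points. It need not be connected or stable. The stack $\MM_n$ of $n$-pointed nodal curves is smooth over $\ZZ$.

Let $\mathfrak N_n$ be the stack of data $(C,x_i;\ \rho\colon\Gamma\to C,\ y_i)$. Here $(C,x_i)$ is a family in $\MM_n$, the space $\Gamma$ is flat, proper and finitely presented with fibers of dimension at most one, and $y_i$ is a section of $\Gamma$ over $x_i$. The stack of all such $\Gamma$ is algebraic and locally of finite type over $\ZZ$ \cite[The stack of curves]{St}, so the same is true of $\mathfrak N_n$. The locus where $\rho$ is an isomorphism is open and is identified with $\MM_n$.

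\begin{defn}
$\GG_n$ is the schematic closure of $\MM_n$ in $\mathfrak N_n$.
\end{defn}

The stack $\GG_n$ is reduced and flat over $\ZZ$. Over any other ring we always use its base change from $\ZZ$.

\begin{lem}\label{points}
Let $\rho\colon\Gamma\to C$ be a geometric point of $\GG_n$.
\begin{enumerate}
\item $\chi(\OO_\Gamma)=\chi(\OO_C)$, and $\rho$ is an isomorphism outside finitely many points of $C$. The fiber over each of these points is a connected union of rational curves. We call these fibers \emph{bubbles}.
\item If $\Gamma_{\rm red}$ is embedded in a projective space so that the cycle $[\Gamma]$ has degree $\mu$, then $h^\mu=0$ for every nilpotent local section $h$ of $\OO_\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
After a field extension, $\rho$ is the special fiber of a family $\Gamma_O\to C_O$ over a complete discrete valuation ring $O$, whose generic fiber is an isomorphism of smooth curves. This is a proper birational morphism from a reduced surface to a normal surface with singularities of type $A$. It is dominated by a sequence of point blow-ups of the minimal resolution of $C_O$. Together with Zariski's main theorem, this gives (1).

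For (2), fix a closed point $z\in\Gamma$ and lift the equation of a general hyperplane through $z$ to $u\in\widehat\OO_{\Gamma_O,z}$. This ring is reduced and of pure dimension two. So it is a finite torsion-free $O[[u]]$-module, and its rank $\mu'$ is at most $\mu$. A lift of $h$ is annihilated by its characteristic polynomial, which has coefficients in the normal ring $O[[u]]$. Since $h$ is nilpotent, this polynomial reduces to a monomial of degree $\mu'$ modulo the maximal ideal of $O$.
\end{proof}

We next show that a node without a bubble does not interact with the rest of $\Gamma$. Consider the morphism $\MM_{n+2}\to\MM_n$ which glues the last two markings. On the open locus where $\rho$ is an isomorphism near these points, gluing identifies $\mathfrak N_{n+2}$ with $\mathfrak N_n\times_{\MM_n}\MM_{n+2}$.

\begin{lem}\label{local}
Let $\xi$ be a geometric point of this locus at which $\rho$ is an isomorphism outside a finite set. There are versal deformation rings $\mathcal R$ of $\xi$ in $\mathfrak N_{n+2}$, and $\mathcal R[[t]]$ of its image in $\mathfrak N_n$, with the following properties. The parameter $t$ smooths the new node, the parameters smoothing the other nodes lie in $\mathcal R$, and the ideal of $\GG_n$ is generated by the ideal of $\GG_{n+2}$ in $\mathcal R$.
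\end{lem}

\begin{proof}
Let $\bar C$ be the glued curve and $\nu$ the new node. Let $R$ be a versal deformation ring of the pointed curve $\bar C$, let $t\in R$ smooth $\nu$, and put $R_0=R/(t)$. Choose an affine open $C^0\subset\bar C\setminus\nu$ containing the markings, the other nodes, and the points over which $\rho$ is not an isomorphism. A first order deformation of the pointed affine curve $C^0$ is determined by its effect on the nodes, and $R_0$ is formally smooth. So the formal deformation of $C^0$ over $R_0$ is already versal. Applying versality to $R\to R_0$, we get a section $R_0\to R$ such that the formal deformation of $C^0$ over $R=R_0[[t]]$ is pulled back from $R_0$.

Over a given infinitesimal deformation of $\bar C$, deforming $(\Gamma,\rho,y_i)$ is the same as deforming its part over $C^0$. Hence, if $\mathcal R$ is versal for this problem over $R_0$, then $\mathcal R[[t]]$ is versal over $R$.

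In the universal nodal curve over $\mathcal R[[t]]$, the set over which $\rho$ is not an isomorphism is finite over the base. It can therefore be computed in the complete local rings at finitely many points of $C^0$. Over these rings $\rho$ is pulled back from $\mathcal R$, by Grothendieck's existence theorem. So the open set $\MM_n$ in $\operatorname{Spec}\mathcal R[[t]]$ is the inverse image of the open set $\MM_{n+2}$ in $\operatorname{Spec}\mathcal R$. Schematic closure commutes with flat base change, and the lemma follows.
\end{proof}

\section{The integral virtual cycle}

In this section we attach a class to every family of nodal curves. Fix a field or Dedekind domain $\Lambda$. A \emph{base} is a quasi-projective $\Lambda$-scheme which is smooth over $\Lambda$ or over the residue field of a maximal ideal. Bases have Chow rings, with pull-backs along all $\Lambda$-morphisms \cite[Ch.~20]{Fu}. An \emph{affine bundle} is a torsor under a vector bundle. Pull-back to an affine bundle is an isomorphism of Chow groups, and every quasi-projective scheme carries one whose total space is affine \cite{Jo}.

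We recall a standard construction \cite[Higher codimension Gysin homomorphisms]{St}, which does not require separatedness. A \emph{virtual normal bundle} of a closed subscheme $Z\subset Y$ is a vector bundle $E$ on $Z$ with a surjection from $E^\vee$ onto the conormal sheaf. It defines a bivariant class, which sends $[Y']$ to $0_E^![C_{Z\times_YY'/Y'}]$ for every pure-dimensional $Y'\to Y$. This class commutes with Gysin maps. If $Z\subset Y_1\subset Y$ and the three virtual normal bundles form a short exact sequence compatible with the conormal sheaves, then the class of $Z\subset Y$ is the composite of the other two.

Let $X$ be smooth and projective of relative dimension $r$ over a base $S$. Products with $X$ are taken over $S$. Fix relatively ample line bundles $L_1,\dots,L_s$ generating a group which contains $K_{X/S}$. The \emph{class} $\alpha$ of a curve is its list of degrees, and $|\alpha|$ is its $L_1$-degree. One may equally use any finer invariant of 1-cycles which is additive and locally constant in families, such as algebraic equivalence over an algebraically closed field.

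Let $T\to S$ be a morphism of bases and $C\to T$ a projective $n$-pointed nodal curve. Put $\GG_T=\GG_n\times_{\MM_n}T$ and $X^n_T=T\times X^n$.

\begin{defn}
$H_\alpha(C,X)$ is the closed subscheme of $\operatorname{Hilb}(C\times X/T)\times X^n$ parameterizing curves $\Gamma\subset C\times X$ of class $\alpha$, with points $y_i\in\Gamma$ over $x_i$, such that $(\Gamma\to C,y_i)$ lies in $\GG_n$.
\end{defn}

By Lemma \ref{points} the Hilbert polynomial is fixed. So the evaluation map $\ev\colon H_\alpha(C,X)\to X_T^n$ is projective.

Choose a finite morphism $C\to\PP^a\times T$, and an embedding of $X$ in a projective space $P_0$ over $S$, given on fibers by a power of $L_1$. With the Segre embedding $\PP^a\times P_0\subset P=\PP^N$ these give a closed embedding of smooth $C$-schemes
$$j\colon C\times X\longrightarrow C\times P .$$
Its normal bundle $\NN=T_P/T_X$ is a quotient of $\OO(1)^{N+1}$.

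Let $\pi\colon D\to W$ be a flat proper curve over a $T$-scheme of finite type, and $f\colon D\to C\times P$ a $T$-morphism. There is a largest closed subscheme of $W$ over which $f$ factors through $j$. Let $W_X$ be its open and closed part where the class is $\alpha$, and let $\mathcal J$ be the ideal of $W_X$. Suppose that $H^1(D_w,\OO(1))=0$ for $w\in W_X$. Then $E_D=\pi_*f^*\NN$ is a vector bundle on $W_X$. Pulling back the equations of $C\times X$ gives a map $f^*\NN^\vee\to\pi^*(\mathcal J/\mathcal J^2)$, that is, a map $E_D^\vee\to\mathcal J/\mathcal J^2$. It is surjective by the maximality of $W_X$. We denote the resulting bivariant class by
$$e_D\colon A_*(W)\longrightarrow A_*(W_X).$$

Take $j$ so positive that $H^1(\Gamma,\OO(1))=0$ on $H_\alpha(C,X)$. Let $H(C,P)$ be the analogous scheme with target $P$, in the degree determined by $\alpha$ and $j$. Let $Y\subset H(C,P)$ be the open set where $H^1(\Gamma,\OO(1))=0$. It is open in the space of maps from $\Gamma$ to $P$ over $\GG_T$. So $Y\to\GG_T$ is smooth, with relative tangent bundle $\pi_*f^*T_P$. Also $Y_X=H_\alpha(C,X)$. For a pure-dimensional closed substack $\KK\subset\GG_T$, let $H_\KK\subset Y_\KK$ be the parts of these schemes over $\KK$, and put
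$$[H_\KK]\vir=e_\Gamma[Y_\KK].$$

\begin{lem}\label{indep}
$[H_\KK]\vir$ has dimension $\dim\KK+c_1(\alpha)+r\chi(\OO_C)$ and is independent of $j$.
\end{lem}

\begin{proof}
In $K$-theory we have $\pi_*f^*T_P-E_\Gamma=R\pi_*f^*T_X$. This gives the dimension. It also shows that the class is the part of that dimension of
$$c(R\pi_*f^*T_X)^{-1}\,c(T_{Y_\KK/\KK})\cap s(H_\KK,Y_\KK).$$
For two choices $Y_1,Y_2$ of $Y_\KK$, embed $H_\KK$ diagonally in the scheme $Y_1\times_\KK Y_2$. Its normal cone there is an extension of its normal cone in $Y_1$ by $T_{Y_2/\KK}$, and symmetrically. So the product of the last two factors is the same for both choices \cite[Examples 4.1.6, 4.2.6]{Fu}.
\end{proof}

Call $C/T$ \emph{versal} if $T\to\MM_n\times_\ZZ S$ is smooth. In that case $\GG_T$ is flat over $S$ and has pure dimension $\dim T$.

\begin{prop}\label{classes}
There is a unique way to assign classes $I_\alpha(C)\in A^*(X^n_T)$ to all $C/T$, compatibly with pull-back in $T$, such that $I_\alpha(C)=\ev_*[H_{\GG_T}]\vir$ for versal families. The series $I(C)=\sum q^\alpha I_\alpha(C)$ has the following properties.
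\begin{enumerate}
\item It commutes with change of the base $S$ and with permutations of the markings.
\item $I(C_1\sqcup C_2)=I(C_1)\cdot I(C_2)$.
\item If $C'$ is obtained from $C$ by erasing a marking, then $I(C')$ is the push-forward of $I(C)$ along the corresponding factor $X$.
\item If $C$ has connected fibers of genus $g$, then $I_0(C)$ is the push-forward of $c_{rg}(R^1\pi_*\OO_C\otimes T_X)$ by the diagonal $X_T\to X^n_T$.
\end{enumerate}
\end{prop}

\begin{proof}
Embed $C$ in $\PP^a\times T$ with $H^1(C_t,\OO(1))=0$. The Hilbert scheme $U$ of such pointed curves over $\ZZ$ is smooth over $\MM_n$. So $C$ is pulled back from a versal family over $S\times_\ZZ U$, and we define $I(C)$ by pull-back. Two maps from $T$ to versal bases $T_1,T_2$ factor through their fiber product over $\MM_n\times_\ZZ S$, which is smooth over both. Since $e_\Gamma$ commutes with smooth pull-back, $I(C)$ is well defined.

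It now suffices to check the properties over $S\times_\ZZ U$. There $Y$ is the base change to $S$ of a reduced scheme flat over $\ZZ$. So $[Y]$ is compatible with Gysin pull-back in $S$, which gives (1).

For (2), work over $S\times_\ZZ U_1\times_\ZZ U_2$. By flatness over $\ZZ$, the stack $\GG$ for a disjoint union is the product of those for the two parts. So, for each distribution of degrees, $Y=Y_1\times_SY_2$ with both factors flat over $S$, and $e_\Gamma=e_{\Gamma_1}e_{\Gamma_2}$. This gives (2).

Erasing a marking induces a projective birational morphism between the schemes $Y$ over $\ZZ$. It preserves fundamental classes, and continues to do so after base change to $S$, since specialization commutes with push-forward. This gives (3).

In class zero there are no bubbles. So $H_0(C,X)=X_T$, the scheme $Y$ is smooth near it, and (4) is the excess intersection formula.
\end{proof}

The stack $\Mbar_{g,n}$ is the quotient of a smooth quasi-projective scheme by a linearized action of a general linear group. In any given codimension, its Chow ring is by definition that of a base approximating it \cite{EG}. So the classes $I_\alpha(C)$ of families of stable curves define
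$$I_{g,n,\alpha}\in A^*(\Mbar_{g,n}\times X^n).$$
This proves part (1) of the Theorem. The construction also commutes with extension of the ground field, by flat pull-back.

\section{Composition laws}

Our aim here is to express the class of a glued curve through the class of the curve before gluing. Integration against the diagonal gives the right answer away from the locus with a bubble at the node. A curve of class $\alpha$ has at most $|\alpha|$ bubbles, and this leads to the following identity.

\begin{prop}\label{cube}
Let $C/T$ have $n$ markings and $m$ further pairs of markings $(x_i',x_i'')$. For $J\subset\{1,\dots,m\}$, let $C_J$ be obtained by gluing the pairs not in $J$. Let $\tr_J$ denote restriction to the diagonal for each pair in $J$, followed by push-forward to $X^n_T$. If $|\alpha|<m$, then
$$\sum_J(-1)^{|J|}\tr_JI_\alpha(C_J)=0 .$$
\end{prop}

\begin{proof}
We may assume that $C/T$ is versal. We will realize the $2^m$ terms by open subsets of one non-separated scheme.

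\emph{Step 1.} Let $\LL_i$ be the tensor product of the tangent lines at $x_i'$ and $x_i''$, and let $T^+$ be the total space of $\bigoplus_{i=1}^m\LL_i$. It suffices to prove the identity over $T^+$. The map $T\to\MM_{n+2|J|}\times_\ZZ S$ classifying $C_J$ is a smooth map followed by an unramified one. The latter is locally cut out by the parameters $t_i$, $i\notin J$, which smooth the glued nodes, and its normal bundle is $\bigoplus_{i\notin J}\LL_i$.

Take the normal cone of the ideal $(t_i)_{i\notin J}$ in $\GG_{n+2|J|}\times_\ZZ S$, pull it back to $T$, and take the product with $\bigoplus_{i\in J}\LL_i$. We obtain a closed substack $\KK_J$, of pure dimension $\dim T^+$, in the stack $\GG_{T^+}$ of the curve $C_J$. This cone computes the Gysin pull-back of the fundamental class from a versal base for $C_J$, and $e_\Gamma$ commutes with Gysin maps. Hence over $T^+$ we have
$$I_\alpha(C_J)=\ev_*[H_J]\vir,\qquad H_J=H_{\KK_J}.$$

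\emph{Step 2.} By Lemma \ref{indep} we may compute all these classes with embeddings $j$ pulled back from one embedding for $C_\emptyset$. Put $Y_J=Y_{\KK_J}$. Let $Y_J'\subset Y_J$ be the subscheme where $y_i'$ and $y_i''$ have the same image in $P$ for all $i\in J$, and let $H_J'=H_J\cap Y_J'$. Over $Y_J'$ we glue $y_i'$ to $y_i''$ for $i\in J$. This gives a curve $\bar\Gamma\to C_\emptyset\times P$, which is flat because $\OO_{\bar\Gamma}$ is the kernel of a surjection from $\OO_\Gamma$ to $\OO_{Y'_J}^{J}$.

For $j$ positive enough, $H^1(\bar\Gamma,\OO(1))=0$ on $H_J'$. Delete from $Y_J$ the closed subset of $Y_J'$ where this fails. Then $Y_J'$ is smooth over $\KK_J$, and is regularly embedded in $Y_J$ with normal bundle $T_P^J$. Here $T_P^J$, and likewise $T_X^J$, is the sum of the tangent spaces at the images of the glued points. On $H_J'$ consider the bundle
$$V=\{(\sigma,w)\in E_\Gamma\oplus T_P^J:\ \sigma(y_i')-\sigma(y_i'')\equiv w_i \bmod T_X\text{ for }i\in J\}.$$
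It is a virtual normal bundle of $H_J'\subset Y_J$, since a first order motion in $Y_J$ satisfies these relations. The exact sequences
$$0\to T_X^J\to V\to E_\Gamma\to0,\qquad 0\to E_{\bar\Gamma}\to V\to T_P^J\to0$$
correspond to the factorizations through $H_J$ and through $Y_J'$. So the Gysin pull-back of $[H_J]\vir$ by the diagonals equals $e_{\bar\Gamma}[Y_J']$, and
\begin{equation}\label{term}
\tr_JI_\alpha(C_J)=\ev_*e_{\bar\Gamma}[Y_J'].
\end{equation}

\emph{Step 3.} Say that an index $i$ is \emph{free} at a point if there is no bubble over the images of $x_i'$ and $x_i''$ in $C_J$. Let $i\notin J$. Where $i$ is free, Lemma \ref{local} exhibits $\GG_{n+2|J|}$ formally as the product of $\GG_{n+2|J|+2}$ with the $t_i$-line, compatibly with the other $t_l$. This persists after base change to $S$. Hence cutting at the $i$-th node identifies $\KK_J$ with $\KK_{J\cup\{i\}}$ over this open locus. It therefore identifies the corresponding open subsets of $Y_J'$ and $Y'_{J\cup\{i\}}$, together with their maps $\bar\Gamma\to C_\emptyset\times P$.

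These identifications commute for different $i$. So we may glue $Y_J'$ to $Y'_{J'}$ along the open sets where all indices in the symmetric difference of $J$ and $J'$ are free. The result is a scheme $\mathbf Y$ with a flat curve $\bar\Gamma$. The scheme $\mathbf Y_X$ is covered by the open sets $H_J'$, each of which is proper over $X^n_{T^+}$.

Represent $e_{\bar\Gamma}[\mathbf Y]$ by a cycle $\sum n_Z[Z]$ on $\mathbf Y_X$. By \eqref{term}, the sum in the proposition is
$$\sum_Zn_Z\sum_J(-1)^{|J|}\ev_*[Z\cap H_J'].$$
The cycle $\ev_*[Z\cap H_J']$ is zero unless $H_J'$ contains the generic point of $Z$, and then it depends only on that point. Since $|\alpha|<m$, some index $i$ is free at that point. Adding or removing $i$ cancels the terms of the inner sum in pairs.
\end{proof}

For a line bundle $\LL$ on $T$, let $\Pi(\LL)$ be the projective completion of its total space, marked by the sections $\infty$ and $0$. Its tangent line at $0$ is $\LL$.

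\begin{lem}\label{insert}
Let $x$ be a marking of $C$ with tangent line $\LL$. Glue $\infty\in\Pi(\LL)$ to $x$, and use $0$ as the marking in place of $x$. This does not change $I(C)$, nor the class of any curve obtained from $C$ by gluing markings.
\end{lem}

\begin{proof}
The blow-up of $C\times\mathbf A^1$ along $x\times0$ is a family over $T\times\mathbf A^1$ with the old curve at $1$ and the new curve at $0$. Pull-backs to $0$ and to $1$ agree on Chow groups.
\end{proof}

For line bundles $\LL',\LL''$ with first Chern classes $u,v$, put
$$G(u)=I(\Pi(\LL');\infty,0),\qquad Q(u,v)=I(\Pi(\LL')\cup_{0=0}\Pi(\LL'');\infty,\infty).$$
After passing to an affine bundle, every line bundle is pulled back from a projective space. By the projective bundle formula, $G$ and $Q$ are therefore universal series in $A^*(X\times X)[u,v][[q]]$. We regard them as correspondences and compose from left to right. By Proposition \ref{classes}(4) their constant terms are the diagonal, so $G$ is invertible over $\ZZ$. Define
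$$\eta(u,v)=G(u)^{-1}\circ Q(u,v)\circ{}^tG(v)^{-1}.$$

\begin{thm}\label{composition}
Let $\bar C$ be obtained from $C$ by gluing two markings $x',x''$, whose tangent lines $\LL',\LL''$ have Chern classes $u,v$. Then
$$I(\bar C)=\langle I(C),\eta(u,v)\rangle .$$
\end{thm}

\begin{proof}
Let $C^+$ be obtained from $C$ by gluing $0\in\Pi(\LL')$ to $x''$. Its last two markings are $x'$ and $\infty$. We first show that
\begin{equation}\label{half}
I(\bar C)=\langle I(C^+),G(u)^{-1}\rangle .
\end{equation}
Join $x'$ to $x''$ by a chain of $m$ copies of $\Pi(\LL')$, each entered at $\infty$ and left at $0$. Apply Proposition \ref{cube} to the $m$ nodes at the points $\infty$. By Lemma \ref{insert}, the term $J=\emptyset$ is $I(\bar C)$. If $|J|=l\ge1$, then cutting detaches $l-1$ non-empty chains, and leaves a non-empty chain at $x''$ and a possibly empty one at $x'$. By Lemma \ref{insert} and Proposition \ref{classes}(2), this term is $\langle I(C^+),G(u)^{l-1}\rangle$. Now
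$$\sum_{l=1}^m(-1)^{l-1}\binom mlG^{l-1}=G^{-1}\bigl(1-(1-G)^m\bigr),$$
and $(1-G)^m$ has no terms with $|\alpha|<m$. As $m$ is arbitrary, \eqref{half} follows.

The curve $C^+$ is itself obtained from $C\sqcup\Pi(\LL')$ by gluing the ordered pair $(x'',0)$. Apply \eqref{half} to this gluing. The curve on the right hand side is then the disjoint union of $C$ and the curve defining $Q$. So $I(C^+)$ is obtained by contracting the factor $x''$ of $I(C)$ and the second factor of $Q(u,v)$ with $G(v)^{-1}$. Substituting in \eqref{half} proves the theorem.
\end{proof}

Part (2) of the Theorem follows by applying this to families of stable curves, connected or with two connected components.

\begin{cor}
Let $X$ be smooth and projective over a field. For $a,b\in A^*(X)$, let $a*b$ be the image of $a\times b$ under the correspondence $I_{0,3}$ followed by $G(0)^{-1}$. This makes $A^*(X)[[q]]$ a commutative associative ring with unit $1$, which deforms the integral Chow ring.
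\end{cor}

\begin{proof}
The series $G(0)$ is symmetric, and $Q(0,0)=G(0)$ by Lemma \ref{insert}. So $\eta(0,0)=G(0)^{-1}$. Associativity follows from Theorem \ref{composition} and the rational equivalence of the boundary points of $\Mbar_{0,4}$. The other statements follow from Proposition \ref{classes}(1), (3) and (4).
\end{proof}

\section{Comparison with the rational classes}

This section proves part (3) of the Theorem, whose hypothesis on $\alpha$ we assume throughout. We will perturb the equations of $X$ along each curve, show that the two virtual cycles differ by cycles of curves with bubbles, and show that these cycles do not contribute.

Chow groups now have rational coefficients. They inject under field extension, so we take the ground field algebraically closed. Let $C/T$ be a versal family of stable $n$-pointed curves of genus $g$, with $T$ connected, and put
$$d=\dim T+c_1(\alpha)+r(1-g).$$

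We first choose $j$. Fix one embedding as in Section 2, with $C\to\PP^a\times T$ a closed immersion. Let $\mathcal A$ be the resulting very ample bundle on the fibers of $C\times X$, and let $\mu$ be the $\mathcal A$-degree of a graph of class $\alpha$. We use an embedding $j$ given by a high power of $\mathcal A$.

Let $F\subset H(C,P)$ be the closed set of those $\Gamma$ whose \emph{support} lies in $C\times X$ and whose cycle has class $\alpha$. For $\Gamma\in F$ put $\Gamma^X=\Gamma\cap(C\times X)$. The curves $\Gamma_{\rm red}$ lie in a bounded family independent of the power chosen. By Lemma \ref{points}(2), $\Gamma^X$ is contained in the curve $\Theta$ cut out by the $\mu$-th powers of generators of the ideal of $\Gamma_{\rm red}$ in $C\times X$. These $\Theta$ can also be taken in a bounded family independent of the power. Finally, the curves $Z$ in fibers of $C\times X$ with $\mathcal A$-degree at most $\mu$ and $\chi(\OO_Z)\le1$ have finitely many Hilbert polynomials. Apply Serre vanishing to the sheaves $\OO_\Theta$, $\OO_Z$ and $\mathcal I_{Z/\Theta}$, and use that $H^1$ is right exact on curves. For a high power we get, for all such $\Gamma$ and $Z$,
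\begin{equation}\label{positive}
H^1(\OO_{\Gamma^X}(1))=H^1(\OO_Z(1))=0,\qquad H^1(\mathcal I_{Z/\Gamma^X}(1))=0\ \text{ if }Z\subset\Gamma^X .
\end{equation}
We may also assume that the factor of $\OO(1)$ coming from $C$ has no $H^1$ on the fibers of $C$. Then $H^1(D,\OO(1))=0$ for every stable map $D\to X$ whose stabilized domain is a fiber of $C$.

Let $W$ be an integral scheme, projective over $T$, with a morphism to $H(C,P)$. Write $f\colon\Gamma\to C\times P$ for the induced family, and $F_W$ for the inverse image of $F$. Choose an affine bundle $\tilde W\to W$ with $\tilde W$ affine, and let $\tilde F$ be the inverse image of $F_W$. Let $\mathcal I$ be the ideal of $C\times X$ in $C\times P$.

\begin{lem}\label{chart}
There is an \'etale morphism $W'\to\tilde W$, which is an isomorphism over $\tilde F$, with the following data.
\begin{enumerate}
\item A vector bundle $\EE_0$ of rank $N-r$ on $\Gamma_{W'}$ with a surjection $\EE_0^\vee\to f^*\mathcal I$. The induced section $\sigma_0$ of $\EE_0$ has zero scheme $f^{-1}(C\times X)$, on which $\EE_0=\NN$.
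\item A smooth scheme $\UU\to W'$ with a section $s$, and a bundle with section $(\EE,\sigma)$ on $\Gamma_\UU$ which restricts to $(\EE_0,\sigma_0)$ along $s$. If $\TT$ is the normal bundle of $s$, then the derivative $\TT_w\to H^0(\Gamma_w^X,\NN)$ of $\sigma$ is surjective for all $w\in\tilde F$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the ideal of $\tilde F$. The ideals $\mathcal J=\mathfrak a\OO_\Gamma+\mathcal I\OO_\Gamma$ and $\mathfrak a\OO_\Gamma$ have the same radical. Put $\mathcal G_i=f^*\mathcal I/\mathcal J^if^*\mathcal I$. The sheaf $\mathcal F_1=\mathcal G_1=f^*\NN^\vee$ is locally free over $\OO_\Gamma/\mathcal J$. Suppose we have a surjection $\mathcal F_i\to\mathcal G_i$, with $\mathcal F_i$ locally free of rank $N-r$ over $\OO_\Gamma/\mathcal J^i$. Lifts to level $i+1$ exist locally. Each of them surjects onto $\mathcal F_i\times_{\mathcal G_i}\mathcal G_{i+1}$, so any two are locally isomorphic. Their automorphisms form a coherent sheaf, and the obstruction to a global lift lies in its $H^2$. This group vanishes on a proper curve over an affine scheme.

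Grothendieck's existence theorem now gives (1) over the $\mathfrak a$-adic completion of $\tilde W$. The data are of finite presentation, so they exist over an \'etale neighborhood of $\tilde F$ by Artin approximation \cite[Approximation for henselian pairs]{St}.

For (2), write $\EE_0$ as a quotient of a sum of copies of a sufficiently negative line bundle. Let $\UU$ parameterize locally free quotients of the same sum together with a section. Near the given section $s$, it is smooth over the stack of pairs $(\EE,\sigma)$. Deformations of a pair on $\Gamma_w$ are governed by the complex $[\mathcal End\,\EE\to\EE]$ in degrees $0$ and $1$. At $s(w)$, for $w\in\tilde F$, the cokernel of this complex is $\NN|_{\Gamma_w^X}$. Since $\Gamma_w$ is a curve, its $\mathbb H^2$ is $H^1(\Gamma_w^X,\NN)$, which vanishes by \eqref{positive}, and its $\mathbb H^1$ surjects onto $H^0(\Gamma_w^X,\NN)$. Shrinking $W'$ and $\UU$ gives (2).
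\end{proof}

We shrink $W'$ further, so that $\Gamma_w$ is supported in $C\times X$ only for $w\in\tilde F$. Let
$$\ev_\dagger\colon A_*(\tilde F)\cong A_*(F_W)\longrightarrow A_*(X^n_T)$$
be the inverse of flat pull-back followed by push-forward.

The next lemma controls the singularities of the reduced curves that will occur. In it $C_0$ is a nodal curve or a point.

\begin{lem}\label{count}
Fix a reduced projective curve $D$ with a morphism to $C_0$. Consider the maps $D\to\PP^N$ of degree $e$ such that $D\to C_0\times\PP^N$ is finite and birational onto its image $Z$, and
$$\chi(\OO_Z)=\chi,\qquad H^1(\OO_Z(1))=0,\qquad \Omega_{Z/C_0}\text{ is locally generated by $r$ elements},$$
where $1\le r\le N$. They form a set of dimension at most $(N+1)e+r\chi(\OO_D)+(N-r)\chi$.
\end{lem}

\begin{proof}
Consider the general map in a component of this set. In general coordinates, the first $r+1$ of them define a finite morphism $Z\to C_0\times\PP^r$ which is unramified at the singular points of $Z$. As $H^1(\OO_D(1))=0$, the map $D\to\PP^r$ depends on at most $(r+1)e+r\chi(\OO_D)$ parameters.

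This map determines the abstract curve $Z$ under $D$ up to finitely many choices. Indeed, let $Z'$ be the reduced image of $D$ in $C_0\times\PP^r$. At a singular point $z$ of $Z$, the complete local ring of $Z'$ surjects onto that of $Z$. So $z$ lies over the finite singular set of $Z'$, and its complete local ring is determined by the set of points of $D$ above it. At all other points $D\to Z$ is an isomorphism.

The remaining $N-r$ coordinates lie in $H^0(\OO_Z(1))$, which has dimension $e+\chi$. Adding the two counts gives the bound.
\end{proof}

\begin{prop}\label{vanish}
Let $K\subset\UU$ be a subvariety at every point of which $\Gamma$ has a bubble and $\sigma$ vanishes on $\Gamma_{\rm red}$. If the class $\ev_\dagger s^![K]$ has dimension $d$, then it is zero.
\end{prop}

\begin{proof}
Let $Z$ be the reduced geometric generic fiber of $\Gamma$ over $K$, and let $R_1,\dots,R_m$ be the components of its bubbles, so $m\ge1$. Replace $K$ by a proper generically finite cover over which $Z$ and the $R_i$ extend to flat subfamilies of $\Gamma$. Then $\sigma$ vanishes on $Z$. Put $K_0=K\times_\UU W'$, which we may assume non-empty. As a set it lies over $\tilde F$.

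Over $K_0$ we have $\sigma=\sigma_0$, so $Z\subset\Gamma^X$. By semicontinuity, the generic curves $Z$ and $R_i$ satisfy the conditions on $H^1$ and on $\Omega$ in Lemma \ref{count}. Both are reduced and connected, so $\chi(\OO)\le1$. By \eqref{positive} and Lemma \ref{chart}, the derivative of $\sigma$ is a surjection of vector bundles on $K_0$,
$$\theta\colon\TT\longrightarrow E_Z=\pi_*(\NN|_Z),$$
and the same holds for each $R_i$. Let $\mathcal C\subset\TT$ be the normal cone of $K_0$ in $K$, so that $s^![K]=0^!_\TT[\mathcal C]$. On the first order neighborhood of $K_0$ in $K$, the sections $\sigma|_Z=0$ and $\sigma_0|_Z$ differ by this derivative. Hence $-\theta|_{\mathcal C}$ is the map, defined in Section 2, which records the first order motion of $Z$ away from $C\times X$.

For a 1-cycle on the generic fiber of $\Gamma$, let $c$ denote the degree of $T_P$ minus the degree of $\EE$. It equals $c_1$ of the specialization of the cycle at any point of $K_0$. Thus $c(\Gamma)=c_1(\alpha)$, and
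\begin{equation}\label{rank}
\rank E_Z=(N+1)\deg Z-c(Z)+(N-r)\chi(\OO_Z).
\end{equation}
If $R_i$ has multiplicity at least two in $\Gamma$, then it specializes to a genus zero class $\beta$ with $\alpha-2\beta$ effective or zero. By hypothesis $\beta$ is not critical. So one of the following two cases occurs.

\emph{Case 1: $c(R_i)\ge0$ for all multiple components $R_i$.} Then $c(Z)\le c_1(\alpha)$. Let $B$ be the closure of the image of $K$ in $\operatorname{Hilb}(C\times P/T)\times P^n$ under $(Z,y_i)$. We claim that
\begin{equation}\label{small}
\dim B<d+\rank E_Z .
\end{equation}

For a general point of $B$, lying over $t\in T$, we build a curve $D$ birational to $Z$. Normalize $C_t$ at the nodes which carry bubbles. For each bubble, attach the normalizations $\PP^1$ of its components one at a time. The point $\infty$ of the first is glued to a branch of $C_t$, and the point $\infty$ of each later one to an earlier one. This is possible because the bubble is connected. If the bubble lies over a node, glue the second branch to a point of these lines. If it lies over a marking $x_i$, choose a preimage of $y_i$ on them.

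In these last two cases one extra point is chosen, but the first attaching point cannot move. So, for fixed $t$, the marked curve $D$ depends on at most $m$ parameters and finitely many discrete choices. Moreover $\chi(\OO_D)=1-g$. Reparameterizing the $m$ lines while fixing $\infty$ gives a $2m$-dimensional family of data with the same image. By Lemma \ref{count} and \eqref{rank},
$$\dim B\le\dim T+m-2m+\rank E_Z+c(Z)+r(1-g),$$
which proves \eqref{small}.

Let $B_0\subset B$ be the subscheme where $Z\subset C\times X$; we keep only the connected components meeting the image of $K_0$. By \eqref{positive}, $E_Z$ is a vector bundle on $B_0$. It contains the normal cone $\mathbf C=C_{B_0/B}$, of dimension $\dim B$. By the description of $\theta|_{\mathcal C}$, the cone $\mathcal C$ lies in $\theta^{-1}(\mathbf C\times_{B_0}K_0)$, which is an affine bundle over $\mathbf C\times_{B_0}K_0$. Hence $s^![K]=0^!_{E_Z}(a)$ for some class $a$ on $\mathbf C\times_{B_0}K_0$.

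Push $a$ forward to $\mathbf C\times_{X^n_T}\tilde F$, descend it to $\mathbf C\times_{X^n_T}F_W$, and push it forward to $\mathbf C$. These operations commute with $0^!_{E_Z}$. So $\ev_\dagger s^![K]$ is the image of $0^!_{E_Z}(a')$ for a class $a'\in A_{d+\rank E_Z}(\mathbf C)$. This group is zero by \eqref{small}.

\emph{Case 2: some $R=R_i$ has $c(R)<3-r$.} We show that $s^![K]=0$ on $K_0$. After blowing up $K$, the curve $R$ lies over a section $K\to C$. Over this section $j$ is the embedding $X\subset P_0$ followed by a family of linear embeddings $P_0\subset P$. Pass to the affine bundle over $K$ of linear retractions $P\dashrightarrow P_0$, and then to a neighborhood of $K_0$. The retraction now embeds $R$ as a flat family of curves in $P_0$.

Let $B'\subset\operatorname{Hilb}(P_0)$ be the closure of the image of $K$. Let $B_0'$ be its subscheme of curves which lie in $X$ and have $H^1(\OO(1))=0$; again we keep only the components meeting the image of $K_0$. Its normal cone $\mathbf C'$ lies in $E'=\pi_*N_{X/P_0}$. The retraction gives a surjection $\TT\to E_R\to E'$ which maps $\mathcal C$ into $\mathbf C'$. Apply Lemma \ref{count} with $C_0$ a point and $D=\PP^1$, and divide by $\operatorname{Aut}\PP^1$. We get
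$$\dim\mathbf C'=\dim B'\le\rank E'+c(R)+r-3<\rank E'.$$

Let $\LL$ be ample on $B_0'$. For large $l$ the bundle $E'\otimes\LL^l$ is globally generated, so a general section misses the twisted cone $\mathbf C'\otimes\LL^l$. The inverse image of this section is an affine subbundle of $\TT\otimes\LL^l$ which misses $\mathcal C\otimes\LL^l$. Hence $0^![\mathcal C\otimes\LL^l]=0$ for large $l$. This class is a polynomial in $l$, being the $\mathbf G_m$-equivariant class of $\mathcal C$ evaluated at $l\,c_1(\LL)$. So it vanishes for $l=0$ as well.
\end{proof}

Let $M=\Mbar_{g,n}(X,\alpha)\times_{\Mbar_{g,n}}T$ be the stack of stable maps, with the virtual class of \cite{Bh,Po}. In characteristic zero this is the class of \cite{LT}; see \cite{KKP}.

\begin{thm}
$\ev_*[M]\vir=I_\alpha(C)$ in $A_d(X^n_T)\otimes\mathbf Q$.
\end{thm}

\begin{proof}
Let $M_P$ be the analogous stack of stable maps to $P$, with universal curve $D\to C\times P$. Then $j$ identifies $M$ with $(M_P)_X$. Near $M$, the stack $M_P$ is smooth over the stack of prestable curves, and the obstruction theory of $M$ is $[\pi_*f^*T_P\to\pi_*f^*\NN]$. So $[M]\vir=e_D[M_P]$. The open set $Y^\circ\subset Y$ of curves without bubbles is smooth. It is also an open substack of $M_P$, dense near $M$.

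Take a component of $Y^\circ$ and its closure in $M_P\times_TH(C,P)$. This stack is proper over $T$ with finite diagonal. By \cite[Theorem 2.7]{EHKV} and Chow's lemma, it has a generically finite cover by an integral scheme $W$ projective over $T$. Over $W$, flatness gives a surjective morphism $D\to\Gamma$. By stability it is an isomorphism wherever $\Gamma$ has no bubble. We claim that
\begin{equation}\label{same}
\ev_*e_D[W]=\ev_*e_\Gamma[W].
\end{equation}

Apply Lemma \ref{chart}. Let $\UU_\Gamma\subset\UU_D\subset\UU$ be the closed subschemes where $\sigma$ vanishes on $\Gamma$, respectively on $D$. Delete from $\UU$ the points of $\UU_\Gamma$ where $H^1(\Gamma,\EE)\ne0$ and the points of $\UU_D$ where $H^1(D,\EE)\ne0$. These form a closed set which misses $s$. Each of the two subschemes is now, in a neighborhood of itself, the zero scheme of a section of the corresponding vector bundle $\pi_*\EE$. Their localized top Chern classes $\epsilon_\Gamma$ and $\epsilon_D$ satisfy
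$$s^!\epsilon_\Gamma=e_\Gamma[W'],\qquad s^!\epsilon_D=e_D[W'].$$
The classes $\epsilon_\Gamma$ and $\epsilon_D$ agree on the open part of $\UU_D$ without bubbles. So their difference is a combination of subvarieties $K$ as in Proposition \ref{vanish}, and \eqref{same} follows.

In positive characteristic $Y$ may have further components, on which every curve has a bubble. Let $W$ be the closure of one of them in $H(C,P)$. Then $\epsilon_\Gamma$ is itself a combination of such subvarieties $K$, so $\ev_*e_\Gamma[W]=0$. Dividing \eqref{same} by the degree of the cover and summing over the components of $Y^\circ$ proves the theorem.
\end{proof}

Taking for $T$ the bases approximating $\Mbar_{g,n}$, we obtain part (3) of the Theorem.

\section{Integrality of GW-invariants}

We end with the consequences for the usual invariants, and with the example that limits them.

\begin{cor}
Let $X$ be a semi-positive smooth projective variety over a field.
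\begin{enumerate}
\item Let $n\ge3$. Every genus zero Gromov--Witten invariant with $n$ insertions from $A^*(X)$ and one from $A^*(\Mbar_{0,n})$ is the degree of an integral zero-cycle on $X$. So it is an integer, divisible by the index of $X$.
\item All coefficients of $\eta-[\Delta]$ are torsion. In particular, if $A^*(X\times X)$ is torsion-free, the integral composition laws hold with the ordinary diagonal.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), $\Mbar_{0,n}$ is a smooth projective scheme. Multiply $I_{0,n,\alpha}$ by the insertions and push forward to a factor $X$.

For (2), work with rational coefficients. Suppose that $\eta_\alpha\ne0$ with $\alpha\ne0$ and $|\alpha|$ minimal. Compare Theorem \ref{composition} with the usual composition law on $\Mbar_{0,n+1}\times\Mbar_{0,n+1}$. In class $\alpha$, after pushing forward to one factor $X$ on each side, the difference is $\eta_\alpha(-\psi',-\psi'')$, where $\psi',\psi''$ are the cotangent classes at the node. So this class vanishes. Since $\psi^{n-2}$ has degree one on $\Mbar_{0,n+1}$, for large $n$ we recover every coefficient of the polynomial $\eta_\alpha$ by integrating against powers of $\psi'$ and $\psi''$. Hence $\eta_\alpha=0$, a contradiction.
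\end{proof}

\begin{example}
Over the complex numbers, let $X$ be the projective completion of the bundle $\OO(-1)^{\oplus3}$ on $\PP^1$, with zero section $B$. Let $h$ be the class of a fiber and $\xi$ the divisor at infinity. The curve $B$ is cut out by three sections $w_1,w_2,w_3$ of $\OO(\xi-h)$. The class $\xi$ is nef and vanishes on no irreducible curve other than $B$, and $-K_X=4\xi-h$. So $\beta=[B]$ has $c_1(\beta)=-1$ and is critical. Let $\ell$ be the class of a line in a fiber, and put $\alpha=2\beta+\ell$. We show that
\begin{equation}\label{quarter}
\langle \mathrm{pt},\xi,\xi\rangle_{0,\alpha}=\tfrac14 .
\end{equation}

Since $\xi\cdot\alpha=1$, the divisor axiom reduces us to $\langle\mathrm{pt}\rangle_{0,\alpha}$. Take a point $x$ with $w_1\ne0$ and $w_2=w_3=0$, and let $M_x\subset\Mbar_{0,1}(X,\alpha)$ be the fiber of the evaluation map over $x$. A map in $M_x$ has one component $D_1$ of $\xi$-degree one, which passes through $x$. The rest of the curve, $D_2$, maps to $B$. The class of $D_1$ is $\ell$ or $\ell+\beta$, because $w_1\neq0$ on it. In the second case $w_1$ would have no zero on $D_1$, so $D_1$ would miss $B$. Hence $D_1$ is the line in a fiber joining $x$ to a point $b\in B$. The curve $D_2$ is a degree two stable map to $B$, attached at a point $p$ over $b$.

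No first order deformation smooths the node $p$. Indeed, suppose that it deforms to $z_1z_2=\varepsilon$, with $z_i$ a coordinate on $D_i$. Modulo $\varepsilon$, the section $w_1$ is locally a unit times $z_1$. So on $D_2\setminus p$ we have $w_1=\varepsilon w'$, where $w'$ is a section of $\OO(-h)$ with a simple pole at $p$. But $\OO(-h)|_{D_2}\cong\omega_{D_2}$, as one sees by comparing degrees on components. This contradicts the residue theorem.

It follows that $M_x$ is the fiber over $b$ of $\Mbar_{0,1}(B,2)\to B$, which is smooth of dimension two. Its obstruction bundle therefore has rank two. All the curves lie in the surface $w_2=w_3=0$, whose normal bundle is $\OO(\xi-h)^{\oplus2}$. So the obstruction bundle surjects onto, and hence equals, the bundle with fiber $H^1(D_2,\OO(-h))^{\oplus2}$. The Euler class of this bundle has degree $1/8$ on $\Mbar_{0,0}(\PP^1,2)$, by the Aspinwall--Morrison formula \cite{Vo}. The marked point over $b$ contributes a factor two. This proves \eqref{quarter}.

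As $\Mbar_{0,3}$ is a point, the usual Gromov--Witten class of type $(0,3,\alpha)$ does not lift to $A^*(X^3)$. This is part (4) of the Theorem.
\end{example}

\begin{thebibliography}{EHKV}
\bibitem[AB]{AB} M. Abouzaid and S. Bai, \emph{Bordism and resolution of singularities}, arXiv:2412.04451.
\bibitem[AMS]{AMS} M. Abouzaid, M. McLean and I. Smith, \emph{Gromov--Witten invariants in complex and Morava-local $K$-theories}, arXiv:2307.01883.
\bibitem[BX1]{BX1} S. Bai and G. Xu, \emph{A new transversality condition on orbifolds and integer-valued Gromov--Witten type invariants}, arXiv:2201.02688.
\bibitem[BX2]{BX2} S. Bai and G. Xu, \emph{Integral Hamiltonian Floer theory: foundations}, arXiv:2606.15847.
\bibitem[Bh]{Bh} K. Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. 127 (1997).
\bibitem[BF]{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).
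\bibitem[Ch]{Ch} Y.-C. Chou, \emph{Integrality of genus zero Gopakumar--Vafa type invariants of semi-positive varieties}, arXiv:2312.01413.
\bibitem[EG]{EG} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).
\bibitem[EHKV]{EHKV} D. Edidin, B. Hassett, A. Kresch and A. Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. 123 (2001).
\bibitem[FO]{FO} K. Fukaya and K. Ono, \emph{Floer homology and Gromov--Witten invariant over integer of general symplectic manifolds: summary}, Adv. Stud. Pure Math. 31 (2001).
\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[Gi]{Gi} A. Givental, \emph{On the WDVV equation in quantum $K$-theory}, Michigan Math. J. 48 (2000).
\bibitem[Jo]{Jo} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. 341, Springer, 1973.
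\bibitem[KKP]{KKP} B. Kim, A. Kresch and T. Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).
\bibitem[Le]{Le} Y.-P. Lee, \emph{Quantum $K$-theory I: foundations}, Duke Math. J. 121 (2004).
\bibitem[LT]{LT} J. Li and G. Tian, \emph{Virtual moduli cycles and Gromov--Witten invariants of algebraic varieties}, J. Amer. Math. Soc. 11 (1998).
\bibitem[Mn]{Mn} C. Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).
\bibitem[Pa]{Pa} J. Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.
\bibitem[Pk]{Pk} B. Parker, \emph{Integral counts of pseudo-holomorphic curves}, arXiv:1309.0585.
\bibitem[Po]{Po} F. Poma, \emph{Gromov--Witten theory of schemes in mixed characteristic}, arXiv:1110.6395.
\bibitem[RT1]{RT1} Y. Ruan and G. Tian, \emph{A mathematical theory of quantum cohomology}, J. Differential Geom. 42 (1995).
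\bibitem[RT2]{RT2} Y. Ruan and G. Tian, \emph{Higher genus symplectic invariants and sigma models coupled with gravity}, Invent. Math. 130 (1997).
\bibitem[Si]{Si} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.
\bibitem[St]{St} \emph{The Stacks project}, stacks.math.columbia.edu; cited by section title.
\bibitem[Vo]{Vo} C. Voisin, \emph{A mathematical proof of a formula of Aspinwall and Morrison}, Compositio Math. 104 (1996).
\end{thebibliography}

\end{document}
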